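\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\sA}{\mathscr A}
\newcommand{\Per}{\mathfrak P_{\mathscr A,s}}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Nonlocal minimal surfaces for Kolmogorov operators]{On the regularity of nonlocal minimal surfaces for Kolmogorov-Fokker-Planck operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a regularity theorem for the sets which minimise the nonlocal perimeter generated by a hypoelliptic diffusion with a drift. Their boundary is an intrinsic $C^{1,\sigma}$ hypersurface outside a closed set of intrinsic codimension at least two, and this bound is optimal for Kolmogorov's operator. The same regularity holds in every Carnot group. This extends the theorem of Caffarelli, Roquejoffre and Savin to geometries in which no monotonicity formula is known.
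\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

For $0<\alpha<1$ the fractional perimeter of a set $E\subset\RN$ is the quantity $\int_E\int_{E^c}|x-y|^{-N-\alpha}dx\,dy$. After normalisation it tends to De Giorgi's perimeter as $\alpha\to1$, and to the volume as $\alpha\to0$, see \cite{BBM}, \cite{MS}. The fundamental theorem of Caffarelli, Roquejoffre and Savin \cite{CRS} states that the boundary of a minimiser is a $C^{1,\sigma}$ hypersurface outside a closed set of dimension at most $N-2$. Almost minimisers were treated in \cite{CG}, the bound was lowered to $N-3$ in \cite{SV}, and $BV$ estimates were obtained in \cite{CSV}. For recent progress on minimal cones see \cite{Ts}, \cite{Pal}, \cite{dPW}. These bounds on the singular set all start from a monotonicity formula, which forces blow-ups to be cones.

The kernel $|x-y|^{-N-\alpha}$ is a superposition of heat kernels, so other diffusions generate perimeters of their own. Consider the operators introduced by H\"ormander in \cite{Ho},
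\begin{equation}\label{A}
\sA u=\tr(Q\nabla^2u)+\langle BX,\nabla u\rangle,\qquad X\in\RN,
\end{equation}
where $Q=Q^\star\ge0$ and $B$ are constant real matrices. We always assume that $\tr B\ge0$, and that $\sA$ is hypoelliptic, i.e., $C(t)=\int_0^te^{\tau B}Qe^{\tau B^\star}d\tau>0$ for $t>0$. The model is Kolmogorov's operator $\Delta_v+\langle v,\nabla_x\rangle$. The semigroup $P_t$ generated by $\sA$ has the kernel
\[
p(X,Y,t)=\frac{(4\pi)^{-N/2}}{\sqrt{\det C(t)}}\exp\Big(-\tfrac14\big\langle C(t)^{-1}(Y-e^{tB}X),Y-e^{tB}X\big\rangle\Big),
\]
with $\int p\,dY=1$ and $\int p\,dX=e^{-t\tr B}$. For $0<s<\frac12$ the associated $s$-perimeter is
\[
\Per(E)=\int_0^\infty\frac1{t^{1+s}}\int_{\RN}P_t\big(|\one_E-\one_E(X)|\big)(X)\,dX\,dt=\int_E\int_{E^c}J(X,Y)\,dY\,dX,
\]
where $J(X,Y)=\int_0^\infty t^{-1-s}\big(p(X,Y,t)+p(Y,X,t)\big)dt$. Garofalo and Tralli proved isoperimetric inequalities for these perimeters in \cite{GTiso}, \cite{GTnew}. Buseghin, Garofalo and Tralli \cite{BGT} computed the limit of $s\,\Per(E)$ as $s\to0^+$, and found that it depends on whether $\tr B$ vanishes. To our knowledge, no regularity result is available for the sets which minimise $\Per$ when $Q$ is degenerate. They are the subject of this paper.

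Given a symmetric kernel $J\ge0$, let $I(A,A')=\int_A\int_{A'}J$. We say that $E$ is a \emph{$\Lambda$-minimiser} in an open set $\Omega$ if, for both $F=E$ and $F=E^c$,
\begin{equation}\label{min}
I(A,F^c)\le I(A,F\setminus A)+\Lambda|A|\qquad\text{for all measurable } A\subset F,\ A\Subset\Omega .
\end{equation}
For sets of locally finite energy this is the usual notion: a modification $E'$ of $E$ in a compact subset of $\Omega$ lowers the localised perimeter by at most $\Lambda|E\triangle E'|$. Indeed, with $A^-=E\setminus E'$ and $A^+=E'\setminus E$, the perimeter changes by
\[
I(A^-,E\setminus A^-)-I(A^-,E^c)+I(A^+,E^c\setminus A^+)-I(A^+,E)+2I(A^-,A^+),
\]
see \cite{CRS}. Solutions of the Plateau problem correspond to $\Lambda=0$. By $\p E$ we mean the set of points all of whose neighbourhoods meet both $E$ and $E^c$ in positive measure.

To state our result we choose suitable coordinates. Hypoellipticity is equivalent to Kalman's rank condition. By Brunovsk\'y's normal form for controllable systems \cite{Br}, there are therefore linear coordinates $X=(X^{(0)},\dots,X^{(q)})$, $X^{(j)}\in\R^{N_j}$, in which
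\begin{equation}\label{brun}
\operatorname{Ran}Q=\R^{N_0}\times\{0\},\qquad B=B_0+M,\qquad\operatorname{Ran}M\subset\operatorname{Ran}Q .
\end{equation}
Here $(B_0X)^{(0)}=0$ and $(B_0X)^{(j)}=B_jX^{(j-1)}$ for $j\ge1$, with $B_j$ surjective. We work in these coordinates, and let
\[
D_0=\sum_j(2j+1)N_j,\qquad\varrho(X,Y)=\inf_{t\in\R}\Big\{|t|^{\frac12}+\sum_j\big|(Y-e^{tB_0}X)^{(j)}\big|^{\frac1{2j+1}}\Big\}.
\]
For $Z\subset\RN$ we denote by $(Z)_r$ the set of those $X$ with $\varrho(X,Y)<r$ for some $Y\in Z$. Our main result is the following.

\begin{theorem}\label{T:main}
Let $0<s<\frac12$, and let $E$ be a $\Lambda$-minimiser of $\Per$ in $\Omega\subset\RN$. There is a relatively closed set $S\subset\p E\cap\Omega$ with the following properties.
\begin{itemize}
\item[(i)] Near each point of $(\p E\cap\Omega)\setminus S$ the set $\p E$ is a continuous graph in a direction of $\R^{N_0}$. It carries a unit normal $\nu(X)\in\R^{N_0}$ such that, for each $0<\sigma<2s$ and all $X,Y\in\p E$ close to that point,
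\[
|\nu(X)-\nu(Y)|\le C\varrho(X,Y)^\sigma,\qquad|\langle\nu(X),Y^{(0)}-X^{(0)}\rangle|\le C\varrho(X,Y)^{1+\sigma}.
\]
\item[(ii)] For every compact $\mathcal C\subset\Omega$, $\ve>0$ and $0<r\le1$,
\[
|(\p E\cap\mathcal C)_r|\le Cr,\qquad|(S\cap\mathcal C)_r|\le C_\ve r^{2-\ve}.
\]
\item[(iii)] The gradient of $\one_E$ in the variables $X^{(0)}$ is a Radon measure in $\Omega$ which gives no mass to $S$. Moreover, for $0<t\le1$,
\[
\int_{\mathcal C}P_t\big(|\one_E-\one_E(X)|\big)(X)\,dX\le C\sqrt t .
\]
\end{itemize}
The constants in \emph{(ii)} and \emph{(iii)} do not depend on $E$.
\end{theorem}

The exponent $2$ in (ii) cannot be improved, and the reason is the drift. For Kolmogorov's operator the half-space $\{x_1>0\}$ is a minimiser. Its boundary is smooth in the Euclidean sense, but it is nowhere a graph in a velocity direction, and it has intrinsic codimension exactly two, see Proposition \ref{P:example}. We also note that (iii) is a bound at the endpoint order $s=\frac12$, although $E$ only minimises an energy of order $s<\frac12$.

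Theorem \ref{T:main} follows from a result on nilpotent groups. Let $\G$ be a simply connected Lie group whose Lie algebra is graded, $V_1\oplus\dots\oplus V_m$ with $[V_i,V_j]\subset V_{i+j}$ and $V_1\ne0$. Let $\delta_r$ be its dilations, and assume that $D=\sum j\dim V_j\ge2$. We denote by $d$ a homogeneous left-invariant distance, and by $\pi:\G\to V_1$ the natural homomorphism. For a unit vector $\nu\in V_1$ let
\[
\ell_\nu=\langle\nu,\pi(\cdot)\rangle,\qquad H_\nu=\{\ell_\nu<0\},\qquad\W_\nu=\{\ell_\nu=0\}.
\]
We consider kernels $J(x,y)=K(x^{-1}y)$, where $K\ge0$ is continuous away from the identity and, for some $0<\alpha<1$,
\begin{equation}\label{K}
K(x^{-1})=K(x),\quad K(\delta_rx)=r^{-D-\alpha}K(x),\quad K>0\text{ a.e. in }\G\text{ and in each }\W_\nu .
\end{equation}
A \emph{blow-up} of $E$ at $x$ is an $L^1_{loc}$ limit of $E_{x,r}=\delta_{1/r}(x^{-1}E)$ along a sequence $r\to0$.

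\begin{theorem}\label{T:group}
Assume \eqref{K}, and let $E$ be a $\Lambda$-minimiser in $\Omega\subset\G$. Let $S$ be the set of points of $\p E\cap\Omega$ at which no blow-up is a half-space $H_\nu$. Then $S$ is relatively closed, and the following holds.
\begin{itemize}
\item[(i)] At each $x_0\in(\p E\cap\Omega)\setminus S$ there is a unique blow-up $H_{\nu(x_0)}$. Near $x_0$ the set $\p E$ is a continuous graph along the lines $\tau\mapsto w\exp(\tau\nu(x_0))$. For each $0<\sigma<\alpha$ and all $x,y\in\p E$ close to $x_0$,
\[
\|\nu(x)-\nu(y)\|\le Cd(x,y)^\sigma,\qquad|\ell_{\nu(x)}(x^{-1}y)|\le Cd(x,y)^{1+\sigma}.
\]
\item[(ii)] For compact $\mathcal C\subset\Omega$, $\ve>0$ and $0<r\le1$, the set $\p E\cap\mathcal C$ is covered by $Cr^{1-D}$ balls of radius $r$, and $S\cap\mathcal C$ by $C_\ve r^{2-D-\ve}$ such balls. The constants do not depend on $E$. In particular, $S$ has Hausdorff dimension at most $D-2$.
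\item[(iii)] The derivatives of $\one_E$ along the left-invariant fields of $V_1$ are Radon measures in $\Omega$ which give no mass to $S$.
\end{itemize}
\end{theorem}

Theorem \ref{T:group} applies to the fractional perimeters of Carnot groups of any step. These were studied in \cite{FMPPS}, and in \cite{CDPP}, where vertical half-spaces were shown to be minimisers. In a Carnot group a function with vanishing horizontal gradient is locally constant, so by (iii) the regular points are dense in $\p E\cap\Omega$.

As an application we consider the sharp form of the isoperimetric inequality in \cite{GTiso}.

\begin{theorem}\label{T:iso}
Assume that $M=0$ in \eqref{brun}, as for Kolmogorov's operator. Then the infimum of $\Per(E)/|E|^{1-2s/D_0}$ over the sets with $0<|E|<\infty$ is positive and is attained. Every optimal set satisfies the conclusions of Theorem \ref{T:main} in $\Omega=\RN$, with $S\neq\p E$.
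\end{theorem}

The main difficulty is the size of $S$. No monotonicity formula is known in these geometries. The domain variations of \cite{SV}, \cite{CSV} are not available either, since a translation which has been cut off need not be Lipschitz for $d$. We borrow from those papers only the idea of comparing a minimiser with its translates. We use it to show that, outside a set of codimension two, the rescaled minimiser is ordered with its translates along the top layer of $\G$, and then that it is invariant under them. The next layer now acts centrally, and the argument can be repeated until only half-spaces are left.

The covering scheme is in the spirit of \cite{CN}, and the successive gain of invariant directions recalls \cite{AKL}. Our improvement of flatness follows the plan of \cite{CRS}, with the calibrations of \cite{Ca}, \cite{Pag} and the oscillation argument of \cite{Si}. We do not prove higher regularity of the regular part. Our constants are not uniform as $\alpha\to1$, so we make no claim about the local sub-Riemannian perimeter.

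The paper is organised as follows. In Section \ref{S:kernel} we show that a minimiser of $\Per$ lifts to a $\Lambda$-minimiser on a graded group. Section \ref{S:basic} contains density estimates, compactness and the key Lemma \ref{L:two}. In Section \ref{S:flat} we prove that flat boundaries are regular. Theorem \ref{T:group} is proved in Section \ref{S:size}, and Theorems \ref{T:main} and \ref{T:iso} in Section \ref{S:final}.

\section{On the kernel $J$ and the Kolmogorov group}\label{S:kernel}

Let $P^0_t$, $p_0$, $J_0$ and $I_0$ be the objects defined above for the pair $(Q,B_0)$. Let $\delta_r$ multiply $X^{(j)}$ by $r^{2j+1}$. Then $\delta_re^{tB_0}=e^{r^2tB_0}\delta_r$, and
\begin{equation}\label{gauss}
p_0(X,Y,t)=g_t(Y-e^{tB_0}X),\qquad g_t=t^{-D_0/2}g_1\circ\delta_{t^{-1/2}},
\end{equation}
where $g_1$ is a centred nondegenerate Gaussian. Our first observation is that $M$ only contributes a volume term.

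\begin{proposition}\label{P:feedback}
For $0<t\le1$ one has
\begin{equation}\label{TV}
\int|p-p_0|(X,Y,t)\,dY+\int|p-p_0|(Y,X,t)\,dY\le C(1+|X|)\sqrt t .
\end{equation}
Consequently, a $\Lambda$-minimiser for $J$ in a bounded open set $\Omega$ is a $\Lambda'$-minimiser for $J_0$ in $\Omega$, with $\Lambda'=\Lambda+C(\sA,s,\Omega)$.
\end{proposition}

\begin{proof}
Differentiating $\tau\mapsto P_{t-\tau}P^0_\tau f$ for $f$ in the Schwartz class, we find
\[
(p-p_0)(X,Y,t)=\int_0^t\int p(X,Z,t-\tau)\,\langle MZ,\nabla_Zp_0(Z,Y,\tau)\rangle\,dZ\,d\tau .
\]
For $\xi\in\operatorname{Ran}Q$ we have $\delta_{\tau^{-1/2}}e^{\tau B_0}\xi=\tau^{-1/2}e^{B_0}\xi$. By \eqref{brun} and \eqref{gauss},
\[
|\langle MZ,\nabla_Zp_0(Z,Y,\tau)\rangle|\le C|Z|\,\tau^{-\frac12-\frac{D_0}2}|\nabla g_1|\big(\delta_{\tau^{-1/2}}(Y-e^{\tau B_0}Z)\big).
\]
The integral in $Y$ of the right-hand side is $C|Z|\tau^{-1/2}$, and its integral in $Z$ is at most $C(1+|Y|)\tau^{-1/2}$. For times at most $1$ we have $\int p(X,Z,\cdot)|Z|\,dZ\le C(1+|X|)$ and $\int p(X,Z,\cdot)\,dX\le1$. This proves \eqref{TV}.

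For $t\ge1$ the left-hand side of \eqref{TV} is at most $4$. Since $s<\frac12$, we obtain $\int|J-J_0|(X,Y)\,dY\le C(1+|X|)$. Hence replacing $J$ by $J_0$ changes each interaction in \eqref{min} by at most $C|A|$.
\end{proof}

Following \cite{LP}, we endow $\G=\RN\times\R$ with the law
\[
(X,t)\cdot(Z,\tau)=(Z+e^{\tau B_0}X,\ t+\tau),
\]
and give $t$ the weight $2$. This is a graded group with $V_1=\R^{N_0}$, $\pi(X,t)=X^{(0)}$ and $D=D_0+2$, and Lebesgue measure is a Haar measure. Let $k(Z,\tau)=\tau^{-1-s}g_\tau(Z)$ for $\tau>0$, let $k=0$ otherwise, and set $K(x)=k(x)+k(x^{-1})$. This kernel is continuous away from the identity, and positive exactly where $\tau\ne0$. It satisfies \eqref{K} with $\alpha=2s$.

\begin{proposition}\label{P:lift}
If $E$ is a $\Lambda$-minimiser for $J_0$ in $\Omega$, then $E\times\R$ is a $\Lambda$-minimiser for $K$ in $\Omega\times\R$.
\end{proposition}

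\begin{proof}
The function $\kappa(X,Y,\tau)=K\big((X,t)^{-1}(Y,t+\tau)\big)$ does not depend on $t$, and $\int\kappa\,d\tau=J_0(X,Y)$. Let $F=E$ or $F=E^c$, and let $A\subset F\times\R$ with $A\Subset\Omega\times\R$. Denote by $A_X\subset\R$ the sections of $A$, and put $f(X)=|A_X|$, $A^\lambda=\{f>\lambda\}$. Then
\begin{align*}
I\big(A,(F\times\R)\setminus A\big)&=\int_F\int_F\int_\R\kappa(X,Y,\tau)\,|A_X\setminus(A_Y-\tau)|\,d\tau\,dY\,dX\\
&\ge\int_F\int_FJ_0(X,Y)\big(f(X)-f(Y)\big)_+dY\,dX=\int_0^\infty I_0(A^\lambda,F\setminus A^\lambda)\,d\lambda .
\end{align*}
Also, $I(A,F^c\times\R)=\int_0^\infty I_0(A^\lambda,F^c)\,d\lambda$ and $|A|=\int_0^\infty|A^\lambda|\,d\lambda$. It remains to apply \eqref{min} to $A^\lambda$ and integrate in $\lambda$.
\end{proof}

\section{Some basic properties of minimisers}\label{S:basic}

In Sections \ref{S:basic}--\ref{S:size}, $\G$ is any graded group and $K$ satisfies \eqref{K}. We use exponential coordinates, so that $x^{-1}=-x$, and a Euclidean norm $\|\cdot\|$ for which the layers are orthogonal. By \cite{HS} we may assume that $d(x,y)=|x^{-1}y|$, where $|\cdot|$ is a subadditive homogeneous norm whose unit ball is $\{\|x\|<1\}$. Thus $\|\pi(x)\|\le|x|$, with equality on $V_1$. We write $U_r(x)$ for the open balls of $d$, and $U_r=U_r(0)$.

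We shall use repeatedly that $K(x)\le C|x|^{-D-\alpha}$, and that
\begin{equation}\label{slab}
|\{x\in U_r\mid|\ell_\nu(x)|\le a\}|\le Car^{D-1}.
\end{equation}
If $E$ is a $\Lambda$-minimiser in $\Omega$, then $E_{x,r}$ is a $\Lambda r^\alpha$-minimiser in $\Omega_{x,r}$. For a ball $U\Subset\Omega$ we have $I(U,U^c)<\infty$, and \eqref{min} gives
\begin{equation}\label{energy}
I(E\cap U,E^c)+I(U\setminus E,E)\le2I(U,U^c)+\Lambda|U| .
\end{equation}

\begin{lemma}\label{L:density}
There is $c_0>0$ with the following property. Let $E$ be a $\Lambda$-minimiser in $U_r(x)$, with $\Lambda r^\alpha\le c_0$. If $|E\cap U_r(x)|\le c_0r^D$, then $|E\cap U_{r/2}(x)|=0$. The same holds for $E^c$.
\end{lemma}

\begin{proof}
We may assume $x=0$ and $r=1$. The kernel is bounded below on some open set. Dilating this set until its measure is $2|A|$, we find $\int_{A^c}K(y^{-1}z)\,dz\ge c|A|^{-\alpha/D}$ for every $y$. Hence $I(A,A^c)\ge c|A|^{1-\alpha/D}$.

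Take $A=E\cap U_\rho$ and $v(\rho)=|A|$. By \eqref{min},
\[
c\,v(\rho)^{1-\frac\alpha D}\le2I(A,E\setminus A)+\Lambda v(\rho)\le C\int_A(\rho-|y|)^{-\alpha}dy+\Lambda v(\rho).
\]
If $c_0$ is small the last term can be absorbed. Integrating over $\rho\in(\rho_1,\rho_2)$ we obtain
\[
v(\rho_1)^{1-\frac\alpha D}\le C(\rho_2-\rho_1)^{-\alpha}v(\rho_2).
\]
De Giorgi's iteration along the radii $\frac12+2^{-i}$ now gives $v(\frac12)=0$, provided that $v(1)$ is small.
\end{proof}

By Lemma \ref{L:density} and the differentiation theorem, $|\p E\cap\Omega|=0$. From now on we modify $E$ on a null set so that $E\cap\Omega$ is open and $\p E\cap\Omega$ is its topological boundary in $\Omega$. We denote by $\mathscr M$ the family of all $0$-minimisers in $\G$, including $\varnothing$ and $\G$, with the topology of $L^1_{loc}$.

\begin{lemma}\label{L:compact}
Let $E_i$ be $\Lambda_i$-minimisers in $U_{R_i}$, with $\Lambda_i\to0$ and $R_i\to\infty$. Then a subsequence converges in $L^1_{loc}$ to some $E\in\mathscr M$. Along it, if $x_i\in\p E_i$ and $x_i\to x$, then $x\in\p E$. In particular, $\mathscr M$ is compact.
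\end{lemma}

\begin{proof}
Choose a continuous, compactly supported $\varphi\ge0$ with $\int\varphi=1$ and $\varphi\le CK$. Then $\varphi_r=r^{-D}\varphi\circ\delta_{1/r}\le Cr^\alpha K$. By \eqref{energy}, the functions $\int\one_{E_i}(\cdot\,y)\varphi_r(y)\,dy$ are within $C_Ur^\alpha$ of $\one_{E_i}$ in $L^1(U)$. For fixed $r$ they are equicontinuous. Hence a subsequence of $E_i$ converges in $L^1_{loc}$ and a.e. to a set $E$, which satisfies \eqref{energy} with $\Lambda=0$ by Fatou's lemma.

Let $A\subset E$ be bounded, with $I(A,E\setminus A)<\infty$. Then $I(A,A^c)<\infty$, and for large $i$
\[
I(A\cap E_i,E_i^c)\le I(A\cap E_i,E_i\setminus A)+\Lambda_i|A| .
\]
Fatou's lemma on the left and dominated convergence on the right give \eqref{min} with $\Lambda=0$. The same argument applies to $E^c$. The statement about boundary points follows from Lemma \ref{L:density}.
\end{proof}

The next lemma says that two minimisers which are close to each other can cross only rarely.

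\begin{lemma}\label{L:two}
Let $E,F\in\mathscr M$, $A=E\setminus F$ and $A'=F\setminus E$. Then
\[
I(A\cap U_3,A')\le\int_{A\cap U_4}\int_AK(x^{-1}y)\min\{d(x,y),1\}\,dy\,dx .
\]
\end{lemma}

\begin{proof}
Let $A_r=A\cap U_r$, which is contained in both $E$ and $F^c$. Applying \eqref{min} to these two sets we find
\begin{align*}
I(A_r,A')+I(A_r,E^c\cap F^c)&\le I(A_r,A\setminus U_r)+I(A_r,E\cap F),\\
I(A_r,A')+I(A_r,E\cap F)&\le I(A_r,A\setminus U_r)+I(A_r,E^c\cap F^c).
\end{align*}
The left-hand sides are finite by \eqref{energy}. Adding, we obtain $I(A_r,A')\le I(A_r,A\setminus U_r)$. We integrate over $r\in(3,4)$, and note that the set of such $r$ with $|x|<r\le|y|$ has length at most $\min\{d(x,y),1\}$.
\end{proof}

\section{The regularity of flat boundaries}\label{S:flat}

We begin with the linearised problem. Fix $\nu$, and let $\W=\W_\nu$. This is a subgroup of homogeneous dimension $D-1$, and its Lebesgue measure is a Haar measure. Up to the end of Lemma \ref{L:liouville}, balls and integrals are taken in $\W$.

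If $\psi$ is smooth and $x$ lies in a compact set, Taylor's formula gives a bounded vector $\zeta(x)\in V_1$ such that
\begin{equation}\label{taylor}
|\psi(xh)-\psi(x)-\langle\zeta(x),\pi(h)\rangle|\le C_\psi|h|^2,\qquad|h|\le1 .
\end{equation}
This holds in $\G$ as well as in $\W$. Since $K$ is even, it follows that
\begin{equation}\label{pv}
\Big|\int_{r'\le|h|<r}\big(\psi(xh)-\psi(x)\big)K(h)\,dh\Big|\le C_\psi r^{1-\alpha},\qquad0<r'<r\le1 .
\end{equation}

Consider functions $u_*\le u^*$ on $\W$, respectively lower and upper semicontinuous, and a measurable function $\bar u$ with $u_*\le\bar u\le u^*$ a.e. Assume that they are $O((1+|x|)^\beta)$ for some $\beta<1+\alpha$. We call $(u_*,\bar u,u^*)$ an \emph{admissible triple} if
\begin{equation}\label{visc}
\liminf_{r\to0}\int_{|h|\ge r}\big(\bar u(xh)-u^*(x)\big)K(h)\,dh\ge0
\end{equation}
whenever a smooth function touches $u^*$ from above at $x$, and if the same is true with $(-\bar u,-u_*)$ in place of $(\bar u,u^*)$. We call $u$ a \emph{solution} if $(u,u,u)$ is admissible. These notions are invariant under left translations, dilations and the maps $u\mapsto au+b$.

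\begin{lemma}\label{L:holder}
Let $0\le\beta<1+\alpha$. There exist $\gamma\in(0,1)$ and $C>0$ such that, for every admissible triple with $|u_*|,|u^*|\le(1+|x|)^\beta$, one has $u_*=u^*=:u$ and $|u(x)-u(y)|\le Cd(x,y)^\gamma$ for $x,y\in U_1$.
\end{lemma}

\begin{proof}
\emph{Step I.} We claim that there exist $\kappa,\eta>0$ with the following property. If an admissible triple satisfies
\[
u^*\le1\text{ in }\overline{U_1},\qquad\int_{|y|>1}\frac{(u^*-1)_+}{|y|^{D+\alpha}}\,dy\le\eta,\qquad|Z|\ge\tfrac12|U_1|,
\]
where $Z=\{\bar u\le0\}\cap U_1$, then $u^*\le1-\kappa$ in $\overline{U_{1/2}}$.

Fix $b\in C_0^\infty(U_{3/4})$ with $0\le b\le1$ and $b=1$ on $\overline{U_{1/2}}$. If the conclusion fails, the maximum of $u^*+\kappa b$ over $\overline{U_1}$ exceeds $1$, and is attained at some $x\in U_{3/4}$. For a.e. $y\in\W$ we then have
\[
\bar u(y)-u^*(x)\le\kappa\big(b(x)-b(y)\big)-(1-2\kappa)\one_Z(y)+(u^*(y)-1)_+ .
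\]
By \eqref{visc} and \eqref{pv}, this gives $(1-2\kappa)\int_ZK(x^{-1}y)\,dy\le C(\kappa+\eta)$. The set $x^{-1}Z\subset U_2$ has measure at least $\frac12|U_1|$, and $K>0$ a.e. in $\W$. The last integral is therefore bounded below by a positive constant. For small $\kappa$ and $\eta$ this is a contradiction.

\emph{Step II.} We construct nested intervals $T_i$, of length $2L2^{-i\gamma}$, which contain the values of $u_*$ and $u^*$ on $\overline{U_{2^{-i}}}$. For $i\le i_0$ we take them centred at $0$, with $L=2^{\beta+i_0\gamma}$. Suppose that $T_0,\dots,T_i$ are given, with $i\ge i_0$. Compose the triple with $\delta_{2^{-i}}$, and map $T_i$ affinely onto $[-1,1]$. The resulting functions $v$ satisfy
\[
|v(y)|-1\le2\big((2|y|)^\gamma-1\big)\ \text{ if }1<|y|\le2^i,\qquad|v(y)|\le2^{1+i\gamma}(2^{-i}|y|)^\beta\ \text{ if }|y|>2^i .
\]
The first region contributes at most $\eta/2$ to the tail integral of Step I, if $\gamma$ is small. The second contributes at most $C2^{i(\gamma-1-\alpha)}\le\eta/2$, if $i_0$ is large. Hence Step I applies to the new triple or to its negative. It yields $T_{i+1}$, provided that $1-\kappa/2\le2^{-\gamma}$. Repeating the construction at every centre proves the lemma.
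\end{proof}

\begin{lemma}\label{L:liouville}
Every solution on $\W$ has the form $u(x)=\langle\xi,\pi(x)\rangle+c$, with $\xi\in V_1\cap\nu^\perp$.
\end{lemma}

\begin{proof}
We first show that the difference $w=u-v$ of two solutions is a solution. Let $w-\psi$ have a local maximum at $x_0$, which we may assume strict. For small $\eta>0$ the function
\[
u(y)-v(x)-\psi(x)-\eta^{-1}\|yx^{-1}\|^2
\]
has a local maximum at a point $(x_\eta,y_\eta)$ which tends to $(x_0,x_0)$ as $\eta\to0$. Thus $u$ is touched from above at $y_\eta$, and $v$ from below at $x_\eta$. Put
\[
\Theta(h)=u(y_\eta h)-u(y_\eta)-v(x_\eta h)+v(x_\eta).
\]
Then $\liminf_{r'\to0}\int_{|h|\ge r'}\Theta K\ge0$. The product $yx^{-1}$ does not change when $x$ and $y$ are multiplied by $h$ on the right. Hence $\Theta(h)\le\psi(x_\eta h)-\psi(x_\eta)$ for $|h|<r_0$, with $r_0$ independent of $\eta$. By \eqref{pv}, $\int_{|h|\ge r}\Theta K\ge-C_\psi r^{1-\alpha}$ for $r<r_0$. Letting $\eta\to0$ and then $r\to0$ we obtain \eqref{visc} for $w$. The other inequality follows by exchanging $u$ and $v$.

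Let now $u$ be a solution with growth exponent $\beta$. By Lemma \ref{L:holder} and scaling, any solution $v$ with growth exponent $\beta'\in[0,\beta]$ satisfies
\begin{equation}\label{scaled}
|v(x)-v(y)|\le C_vR^{\beta'-\gamma}d(x,y)^\gamma,\qquad x,y\in U_R,\ R\ge1 .
\end{equation}
In particular, $v$ is constant if $\beta'<\gamma$.

Put $\G_j=\exp(V_j\oplus\dots\oplus V_m)$. This is a normal subgroup, and $[\G,\G_j]\subset\G_{j+1}$. Suppose that $u$ is invariant under $\G_{j+1}$, which is trivially true for $j=m$, and let $z\in\G_j\cap\W$. Then $u(xz)=u(zx)$. Hence $\Delta_zu=u(\cdot\,z)-u$ is again a $\G_{j+1}$-invariant solution, and by \eqref{scaled} it has growth exponent $(\beta-\gamma)_+$. Iterating, we see that some power of $\Delta_z$ annihilates $u$. Therefore $i\mapsto u(xz^i)$ is a polynomial on $\mathbb Z$. Since $|z^i|\le C_z|i|^{1/j}$ and $\beta<2$, it is constant when $j\ge2$, and affine when $j=1$.

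By descending induction, $u$ is a continuous function of $\pi(x)$ whose second differences vanish. It is therefore affine.
\end{proof}

We return to $\G$, and fix $0<\sigma<\alpha$. We say that $E$ is \emph{$a$-flat in $U_r(x)$ in the direction $\nu$} if
\[
(x^{-1}E\,\triangle\,H_\nu)\cap U_r\subset\{|\ell_\nu|\le a\}.
\]
If this holds for two distinct directions $\nu,\nu'$, we test it at the point $\frac r2(\nu'-\nu)/\|\nu'-\nu\|\in V_1$ and find
\begin{equation}\label{normals}
\|\nu-\nu'\|\le4a/r .
\end{equation}

\begin{proposition}\label{P:improve}
There exists $k_0$ with the following property. Let $E$ be a $1$-minimiser in $U_1$ with $0\in\p E$, and let $k\ge k_0$. Suppose that for $i=0,\dots,k$ the set $E$ is $2^{-i(1+\sigma)}$-flat in $U_{2^{-i}}$ in some direction. Then the same is true for $i=k+1$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $E_k$ along a sequence $k\to\infty$. Let $\nu_k$ be the direction of $E_k$ at the scale $2^{-k}$, and put
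\[
\ell_k=\ell_{\nu_k},\qquad\ve_k=2^{-k\sigma},\qquad F_k=\delta_{2^k}E_k .
\]
Then $F_k$ is a $\Lambda_k$-minimiser in $U_{2^k}$, with $\Lambda_k=2^{-k\alpha}=o(\ve_k)$. By \eqref{normals}, the direction at the scale $2^{j-k}$ differs from $\nu_k$ by at most $C\ve_k2^{j\sigma}$. Hence
\begin{equation}\label{trap}
F_k\triangle H_{\nu_k}\subset\{y\in\G\mid|\ell_k(y)|\le C\ve_k(1+|y|)^{1+\sigma}\},
\end{equation}
the inclusion being trivial for $|y|\ge2^k$.

\emph{Step I: the limit triple.} We may assume that $\nu_k\to\nu$, and we set $\W=\W_\nu$. By \eqref{trap}, along a subsequence the measures $\ve_k^{-1}(\one_{F_k}-\one_{H_{\nu_k}})\,dy$ converge weakly to a measure on $\W$ with a locally bounded density $\bar u$. For $x\in\W$ define
\begin{align*}
u^*(x)&=\sup\big\{\limsup\ell_k(x_k)/\ve_k\mid x_k\in\overline{F_k},\ x_k\to x\big\},\\
u_*(x)&=\inf\big\{\liminf\ell_k(x_k)/\ve_k\mid x_k\in\overline{F_k^c},\ x_k\to x\big\}.
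\end{align*}
By \eqref{trap} these functions are $O((1+|x|)^{1+\sigma})$. They are upper and lower semicontinuous, respectively. Since $x$ is a limit of points of $\p F_k$, we have $u_*\le u^*$. Since $0\in\p F_k$, we have $u_*(0)\le0\le u^*(0)$.

If $u^*(x)<c$, then $F_k\subset\{\ell_k<c\ve_k\}$ in a fixed neighbourhood of $x$ for large $k$. Hence $\bar u\le c$ a.e. near $x$. This shows that $\bar u\le u^*$ a.e., and in the same way $u_*\le\bar u$ a.e.

\emph{Step II: the triple is admissible.} By symmetry it suffices to prove \eqref{visc}. Let $\psi$ touch $u^*$ from above at $x_0$. We extend $\psi$ smoothly to $\G$. We may assume that $u^*<\psi$ on $\W\cap\overline{U_{2r_0}(x_0)}\setminus\{x_0\}$, for some $r_0\le1$. Put $\phi_k=\ell_k-\ve_k\psi$. Along a further subsequence there are $x_k\in\overline{F_k}$ with $x_k\to x_0$ and $\phi_k(x_k)=o(\ve_k)$. Thus, for suitable $\eta_k\to0^+$, the open sets
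\[
A_k=F_k\cap U_{2r_0}(x_0)\cap\{\phi_k>-\eta_k\ve_k\}
\]
are not empty. If $y_k\in A_k$, then $\ell_k(y_k)=O(\ve_k)$, and every limit point $y$ of $y_k$ lies in $\W$ and satisfies $u^*(y)\ge\psi(y)$. Therefore
\begin{equation}\label{yk}
y_k\to x_0,\qquad\ell_k(y_k)/\ve_k\to u^*(x_0).
\end{equation}

Fix $0<r<r_0$. For large $k$ and all $x\in A_k$ we have $A_k\subset U_r(x)\subset U_{2r_0}(x_0)$. Let $\chi_k=\one_{F_k}-\one_{F_k^c}$. If $x\in A_k$ and $y\in U_r(x)\setminus A_k$, then
\[
\chi_k(y)\le\sgn(\phi_k(x)-\phi_k(y)).
\]
Indeed, this is obvious if $y\notin F_k$, whereas if $y\in F_k$ then $\phi_k(y)\le-\eta_k\ve_k<\phi_k(x)$. The right-hand side is antisymmetric in $(x,y)$, so its integral over $A_k\times A_k$ against a truncation of $K$ vanishes. For $0<r'<r$ we infer
\begin{equation}\label{calib}
\int_{A_k}\int_{A_k^c\setminus U_{r'}(x)}\chi_k(y)K(x^{-1}y)\,dy\,dx\le\int_{A_k}\big(\mathcal N(x)+\mathcal F(x)\big)dx,
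\end{equation}
where
\[
\mathcal N(x)=\int_{r'\le|h|<r}\sgn\big(\phi_k(x)-\phi_k(xh)\big)K(h)\,dh,\qquad\mathcal F(x)=\int_{|h|\ge r}\chi_k(xh)K(h)\,dh .
\]
By \eqref{taylor},
\[
\phi_k(x)-\phi_k(xh)=-\tilde\ell(h)+O(\ve_k|h|^2),\qquad\tilde\ell(h)=\langle\nu_k-\ve_k\zeta(x),\pi(h)\rangle .
\]
The odd function $\sgn\tilde\ell$ has zero integral against $K$ on annuli. Using \eqref{slab} on dyadic annuli, we thus find
\[
|\mathcal N(x)|\le2\int_{\{|h|<r,\ |\tilde\ell(h)|\le C\ve_k|h|^2\}}K(h)\,dh\le C_\psi\ve_kr^{1-\alpha}.
\]
As $r'\to0$, the left-hand side of \eqref{calib} tends to $I(A_k,F_k\setminus A_k)-I(A_k,F_k^c)$, which is at least $-\Lambda_k|A_k|$. Since $|A_k|>0$, there exists $y_k\in A_k$ with
\[
\mathcal F(y_k)\ge-\Lambda_k-C_\psi\ve_kr^{1-\alpha}.
\]
Using again that $K$ is even, we can write
\[
\frac{\mathcal F(y_k)}{\ve_k}=\frac2{\ve_k}\int_{d(y_k,y)\ge r}\big(\one_{F_k}(y)-\one_{\{\ell_k<\ell_k(y_k)\}}(y)\big)K(y_k^{-1}y)\,dy .
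\]
By \eqref{trap} and \eqref{slab}, for large $R$ the region $|y|>R$ contributes $O(R^{\sigma-\alpha})$, uniformly in $k$. On bounded sets we use \eqref{yk}, the definition of $\bar u$, and the fact that the sphere $\{d(x_0,\cdot)=r\}$ is a null set in $\W$. In the limit we obtain
\[
2\int_{\W\setminus U_r}\big(\bar u(x_0h)-u^*(x_0)\big)K(h)\,dh\ge-C_\psi r^{1-\alpha},
\]
and \eqref{visc} follows.

\emph{Step III.} By Lemmas \ref{L:holder} and \ref{L:liouville}, $u_*=u^*=\langle\xi,\pi(\cdot)\rangle$ for some $\xi\perp\nu$. By \eqref{trap} and the definition of $u_*$ and $u^*$, it follows that $F_k$ is $o(\ve_k)$-flat in $U_{1/2}$ in the direction of $\nu_k-\ve_k\xi$. For large $k$ this contradicts the choice of $E_k$.
\end{proof}

\begin{corollary}\label{C:eps}
There exist $\ve_0,c,C>0$ with the following property. Let $E$ be a $1$-minimiser in $U_4$ such that $0\in\p E$ and $|(E\triangle H_\nu)\cap U_4|<\ve_0$ for some $\nu$. Then:
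\begin{itemize}
\item[(a)] for each $x\in\p E\cap U_1$ there is $\nu(x)$ such that $E$ is $Cr^{1+\sigma}$-flat in $U_r(x)$ in the direction $\nu(x)$, for all $r\le1$; moreover $\|\nu(x)-\nu(y)\|\le Cd(x,y)^\sigma$;
\item[(b)] near $0$ the set $\p E$ is a continuous graph along the lines $\tau\mapsto w\exp(\tau\nu(0))$, and for $h\le1$ the set $\p E\cap U_c$ is covered by $Ch^{1-D}$ balls of radius $h$.
\end{itemize}
\end{corollary}

\begin{proof}
By Lemma \ref{L:density}, $E$ is $C\ve_0^{1/D}$-flat in $U_3$ in the direction $\nu$. Since $\ell_\nu$ is a homomorphism, $E$ is $2C\ve_0^{1/D}$-flat in $U_1(x)$ for every $x\in\p E\cap U_1$. If $\ve_0$ is small, Proposition \ref{P:improve} applies to $x^{-1}E$ with $k=k_0$, and then inductively for all $k$. By \eqref{normals} the resulting directions converge at the rate $2^{-k\sigma}$, which gives the first part of (a).

If $r=d(x,y)$ is small, then $|\ell_{\nu(y)}(y^{-1}x)|\le Cr^{1+\sigma}$. Hence $E$ is $Cr^{1+\sigma}$-flat in $U_r(x)$ in both directions $\nu(x)$ and $\nu(y)$, and \eqref{normals} gives the second part.

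Put $\nu_0=\nu(0)$. By (a), for small $c$ we have $|\ell_{\nu_0}(x^{-1}y)|\le\frac12d(x,y)$ for all $x,y\in\p E\cap U_c$. Suppose that $z$ and $z\exp(\tau\nu_0)$ are within distance $h\ge0$ of such points $x$ and $y$. Then $|\tau|-2h\le\frac12(|\tau|+2h)$, that is, $|\tau|\le6h$.

Taking $h=0$ we see that each line meets $\p E\cap U_c$ at most once. The lines passing near $0$ do meet it, because by (a) they join $E$ to its exterior inside $U_c$. The graph is closed, hence continuous. Finally, the map $(w,\tau)\mapsto w\exp(\tau\nu_0)$ from $\W_{\nu_0}\times\R$ to $\G$ preserves measure. The $h$-neighbourhood of $\p E\cap U_c$ therefore has measure at most $Ch$, which gives the covering bound.
\end{proof}

\section{The size of the singular set: Proof of Theorem \ref{T:group}}\label{S:size}

We fix one $\sigma$ and the corresponding $\ve_0$. We say that $x\in\p E$ is \emph{flat at the scale $r$} if $|(E_{x,r}\triangle H_\nu)\cap U_4|<\ve_0$ for some $\nu$. For $0<h\le1$ we consider the two sets
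\[
T^\p_h(E)=\p E,\qquad T^S_h(E)=\{x\in\p E\mid x\text{ is flat at no scale }r\in[h,1]\}.
\]
Let $T_h$ denote either of them. Let $\mathsf N(E,h)$ be the least number of open balls of radius $h$ needed to cover $T_h(E)\cap\overline{U_1}$. We write $\mathsf N^\p$ or $\mathsf N^S$ when the choice matters. We need two properties.

First, let $E_i\to E$ as in Lemma \ref{L:compact}. Flatness is an open condition, so limits of points of $T_h(E_i)$ belong to $T_h(E)$. Hence
\begin{equation}\label{usc}
\mathsf N(E_i,h)\le\mathsf N(E,h)\qquad\text{for large }i .
\end{equation}
Secondly, by scaling,
\begin{equation}\label{submult}
T_{\theta h}(E)\cap U_h(y)\ \text{ is covered by }\mathsf N(E_{y,h},\theta)\text{ balls of radius }\theta h .
\end{equation}

We call $\mathscr F\subset\mathscr M$ a \emph{family} if it is closed, and invariant under all the maps $E\mapsto E_{y,h}$. We define $\dim\mathscr F$ as the infimum of the $\gamma\ge0$ for which $\sup_{E\in\mathscr F,\,0<h\le1}h^\gamma\,\mathsf N(E,h)<\infty$. Clearly $\dim\mathscr F\le D$.

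Given two families $\mathscr F'\subset\mathscr F$ and $b\ge0$, we say that $\mathscr F$ \emph{reduces to $\mathscr F'$ with exponent $b$} if the following holds. For every relatively open $\mathscr U\subset\mathscr F$ containing $\mathscr F'$ there is $C$ such that, for all $E\in\mathscr F$ and $h\le1$, any $h$-separated subset of
\[
\{y\in U_2\mid E_{y,h}\notin\mathscr U\}
\]
has at most $Ch^{-b}$ points. It suffices to check this for small $h$.

\begin{lemma}\label{L:reduce}
If $\mathscr F$ reduces to $\mathscr F'$ with exponent $b$, then $\dim\mathscr F\le\max\{\dim\mathscr F',b\}$.
\end{lemma}

\begin{proof}
Let $\gamma>\max\{\dim\mathscr F',b\}$, and choose $\theta<1$ so that $\mathsf N(\cdot,\theta)\le\theta^{-\gamma}$ on $\mathscr F'$. By \eqref{usc} the set $\mathscr U=\{E\in\mathscr F\mid\mathsf N(E,\theta)\le\theta^{-\gamma}\}$ is relatively open. Given $E\in\mathscr F$, take an optimal covering of $T_h(E)\cap\overline{U_1}$ by balls $U_h(y)$. Their centres lie in $U_2$.

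To the balls with $E_{y,h}\in\mathscr U$ we apply \eqref{submult}. The other ones are contained in $Ch^{-b}$ balls of radius $2h$. Since $T_{\theta h}\subset T_h$, we obtain
\[
\mathsf N(E,\theta h)\le\theta^{-\gamma}\,\mathsf N(E,h)+C\theta^{-D}h^{-b}.
\]
Since $b<\gamma$, iteration gives $\mathsf N(E,h)\le Ch^{-\gamma}$.
\end{proof}

Recall that $\G_j=\exp(V_j\oplus\dots\oplus V_m)$. We introduce the families of invariant and of ordered minimisers,
\begin{align*}
\mathscr I_j&=\{E\in\mathscr M\mid Eg=E\text{ for all }g\in\G_j\},\\
\mathscr O_j&=\{E\in\mathscr I_{j+1}\mid\text{for each }g\in\G_j,\ Eg\subset E\text{ or }E\subset Eg\},
\end{align*}
where the relations hold up to null sets. They are indeed families, since
\begin{equation}\label{commute}
(E\,\delta_hg)_{y,h}=E_{y,h}\,g .
\end{equation}
They form a chain
\begin{equation}\label{chain}
\mathscr M=\mathscr I_{m+1}\supset\mathscr O_m\supset\mathscr I_m\supset\dots\supset\mathscr O_2\supset\mathscr I_2\supset\mathscr O_1 .
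\end{equation}
The next three lemmas control its links and its last term.

\begin{lemma}\label{L:order}
Let $\beta_0=\dim^\p\mathscr M$, let $1\le j\le m$, and let $b\ge0$ satisfy
\[
b>\max\{\beta_0-1,\ 2\beta_0-D-\alpha\}.
\]
Then $\mathscr I_{j+1}$ reduces to $\mathscr O_j$ with exponent $b$.
\end{lemma}

\begin{proof}
For $g\in\G_j$ and $R\ge1$ consider the functional
\[
\Phi_{g,R}(F)=I\big((F\setminus Fg)\cap U_R,\ (Fg\setminus F)\cap U_R\big).
\]
It is lower semicontinuous by Fatou's lemma. Since $K>0$ a.e., each $F\in\mathscr I_{j+1}\setminus\mathscr O_j$ has $\Phi_{g,R}(F)>0$ for some $g$ and $R$. The set $\mathscr I_{j+1}\setminus\mathscr U$ is compact. Hence there are $g_1,\dots,g_l\in\G_j$, $R\ge1$ and $c>0$ such that $\sum_i\Phi_{g_i,R}\ge c$ on it.

Let $E\in\mathscr I_{j+1}$ and $h\le1/R$. Suppose that there are $n$ points $y\in U_2$, $h$-separated, with $E_{y,h}\notin\mathscr U$. The balls $U_{Rh}(y)$ lie in $U_3$ and have bounded overlap. By \eqref{commute} and scaling,
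\begin{equation}\label{count}
n\,h^{D-\alpha}\le C\sum_iI(A_i\cap U_3,A_i'),\qquad A_i=E\setminus E\delta_hg_i,\quad A_i'=E\delta_hg_i\setminus E .
\end{equation}

In general a right translate of a minimiser is not a minimiser. Here, however, $E$ is $\G_{j+1}$-invariant and $[\G,\G_j]\subset\G_{j+1}$. Therefore $E\,\delta_hg_i=(\delta_hg_i)E$, and this set belongs to $\mathscr M$. We can thus apply Lemma \ref{L:two}.

Balls are connected, so $A_i$ lies within distance $Ch$ of $\p E$. Fix $\beta\in(\beta_0,D+\alpha)$. The definition of $\beta_0$, applied to rescalings of $E$, gives
\[
|A_i\cap U_\rho(x)|\le Ch^{D-\beta}\rho^\beta,\qquad x\in\G,\ \rho\ge h .
\]
Summing over dyadic radii $\rho$, for every $x$ we find
\begin{align*}
\int_{A_i}K(x^{-1}y)\min\{d(x,y),1\}\,dy&\le Ch^{1-\alpha}+C\sum_{\rho\ge h}\min\{\rho,1\}\,\rho^{-\alpha}\Big(\frac h\rho\Big)^{D-\beta}\\
&\le C\big(h^{1-\alpha}+h^{D-\beta}\big)\log\frac2h .
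\end{align*}
Since $|A_i\cap U_4|\le Ch^{D-\beta}$, Lemma \ref{L:two} and \eqref{count} yield
\[
n\le C\big(h^{1-\beta}+h^{D+\alpha-2\beta}\big)\log\frac2h .
\]
If $\beta$ is close enough to $\beta_0$, this is at most $Ch^{-b}$.
\end{proof}

\begin{lemma}\label{L:invariant}
For $2\le j\le m$ the family $\mathscr O_j$ reduces to $\mathscr I_j$ with exponent $D-2$.
\end{lemma}

\begin{proof}
By compactness there are $g_1,\dots,g_l\in\G_j$, $R\ge1$ and $c>0$ such that $\sum_i|(F\triangle Fg_i)\cap U_R|\ge c$ for all $F\in\mathscr O_j\setminus\mathscr U$. With $E\in\mathscr O_j$ and $n$ as in the previous proof, we obtain
\[
n\,h^D\le C\sum_i|(E\triangle E\delta_hg_i)\cap U_3| .
\]
Take $\psi\in C_0^\infty(\G)$ with $\psi\ge\one_{U_3}$. The sets $E$ and $E\delta_hg_i$ are nested, and $\|\delta_hg_i\|\le Ch^j\le Ch^2$. Hence
\[
|(E\triangle E\delta_hg_i)\cap U_3|\le\Big|\int_E\big(\psi(x\,\delta_hg_i)-\psi(x)\big)dx\Big|\le Ch^2,
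\]
and $n\le Ch^{2-D}$.
\end{proof}

\begin{lemma}\label{L:last}
Every $E\in\mathscr O_1$ is $\varnothing$, $\G$, or a half-space $\{\ell_\nu<c\}$. Consequently, $\dim^\p\mathscr O_1\le D-1$ and $\dim^S\mathscr O_1=0$.
\end{lemma}

\begin{proof}
We have $E=\pi^{-1}(E')$, where $E'\subset V_1$ is nested with each of its translates. Let $f$ be a mollification of $\one_{E'}$. For each $\xi\in V_1$ the difference $f(\cdot+\xi)-f$ does not change sign, and hence neither does $\p_\xi f$. It follows that all the nonzero values of $\nabla f$ are positive multiples of a single vector. Thus $f$ is a monotone function of one linear coordinate. In the limit the same is true for $\one_{E'}$.

The first bound now follows from \eqref{slab}. The second holds because each boundary point of a half-space is flat at every scale.
\end{proof}

\begin{proposition}\label{P:dim}
One has $\dim^\p\mathscr M\le D-1$ and $\dim^S\mathscr M\le D-2$.
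\end{proposition}

\begin{proof}
We run through the chain \eqref{chain} twice, using Lemmas \ref{L:reduce}--\ref{L:last}. For $T^\p$, since $\beta_0\le D$, we find
\[
\beta_0\le\max\{D-1,\ \beta_0-1,\ 2\beta_0-D-\alpha\}\le\max\{D-1,\ \beta_0-\alpha\}.
\]
This forces $\beta_0\le D-1$. Hence Lemma \ref{L:order} holds for every $b>D-2$. Running through the chain for $T^S$ now gives $\dim^S\mathscr M\le D-2$.
\end{proof}

We can now give the

\begin{proof}[Proof of Theorem \ref{T:group}]
If a blow-up of $E$ at $x_0$ is a half-space, then Corollary \ref{C:eps} applies to $E_{x_0,r}$ for suitable small $r$. This is true for each $\sigma<\alpha$. It proves (i), and shows that $S$ is relatively closed.

To prove (ii), fix $\gamma\in(D-2,D-1)$. By Proposition \ref{P:dim} there is $\theta<1$ such that $\mathsf N^S(\cdot,\theta)\le\theta^{-\gamma}$ on $\mathscr M$. By Lemma \ref{L:compact} and \eqref{usc}, there is $\eta\in(0,\frac14)$ such that the same bound holds for all $\eta$-minimisers in $U_{1/\eta}$.

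Let $F$ be an $\eta$-minimiser in $U_{2+1/\eta}$. For $y\in U_2$ and $h\le1$ the set $F_{y,h}$ is an $\eta$-minimiser in $U_{1/\eta}$. Iterating \eqref{submult} we therefore obtain
\begin{equation}\label{NS}
\mathsf N^S(F,h)\le Ch^{-\gamma},\qquad0<h\le1 .
\end{equation}
By Corollary \ref{C:eps}, the singular points of $F$ in $\overline{U_1}$ belong to every $T^S_h(F)$.

Next, let $h=2^{-l}$, and write $T_r=T^S_r(F)\cap\overline{U_1}$. The set $\p F\cap\overline{U_1}$ is the union of $T_h$ and of the sets
\[
Z_0=(\p F\cap\overline{U_1})\setminus T_1,\qquad Z_i=T_{2^{1-i}}\setminus T_{2^{-i}},\quad1\le i\le l .
\]
Each point of $Z_i$ is flat at some scale in $[2^{-i},2^{1-i}]$. By \eqref{NS}, $Z_i$ is covered by $C2^{i\gamma}$ balls of radius $c2^{-i}$ centred in $Z_i$, with $c$ as in Corollary \ref{C:eps}. By part (b) of that corollary, the portion of $\p F$ in each of them is covered by $C(2^{-i}/h)^{D-1}$ balls of radius $h$. Since $\gamma<D-1$,
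\begin{equation}\label{Nb}
\mathsf N^\p(F,h)\le Ch^{-\gamma}+Ch^{1-D}\sum_{i\ge0}2^{i(\gamma-D+1)}\le Ch^{1-D}.
\end{equation}
There is $r_0>0$, independent of $E$, such that \eqref{NS} and \eqref{Nb} apply to $F=E_{x,r}$ for all $x\in\mathcal C$ and $r\le r_0$. Since $\gamma$ can be taken arbitrarily close to $D-2$, this proves (ii).

Finally, let $\xi\in V_1$ be a unit vector. By \eqref{Nb} we have $|(F\triangle F\exp(h\xi))\cap U_{1/2}|\le Ch$ for small $h$. The derivative $\xi\one_F$ is thus a measure in $U_{1/2}$, with mass at most $C$. Scaling back, we find
\[
|\xi\one_E|(U_{r/2}(x))\le Cr^{D-1},\qquad x\in\mathcal C,\ r\le r_0 .
\]
Together with the covering of $S\cap\mathcal C$ in (ii), this proves (iii).
\end{proof}

\section{Back to the operators $\sA$: Proofs of Theorems \ref{T:main} and \ref{T:iso}}\label{S:final}

\begin{proof}[Proof of Theorem \ref{T:main}]
The statement is local, so we may assume that $\Omega$ is bounded. By Propositions \ref{P:feedback} and \ref{P:lift}, the set $\tilde E=E\times\R$ is a $\Lambda'$-minimiser in $\Omega\times\R$ for the group and kernel of Section \ref{S:kernel}. We apply Theorem \ref{T:group}.

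Translations in $t$ are left translations which preserve $\tilde E$. Hence the singular set of $\tilde E$ has the form $S\times\R$, and its normal does not depend on $t$. We also have
\[
(X,t)\exp(\xi)=(X+\xi,t)\ \text{ for }\xi\in V_1,\qquad\varrho(X,Y)\simeq\inf_{t\in\R}d\big((X,0),(Y,t)\big).
\]
Thus (i) and the first assertion of (iii) follow from the corresponding parts of Theorem \ref{T:group}.

For $Z\subset\mathcal C$ and $r\le1$, the set $(Z)_r\times[0,1]$ lies in the $Cr$-neighbourhood of $Z\times[-1,2]$ in $\G$. Since a ball of radius $r$ has measure $cr^D$, the covering bounds of Theorem \ref{T:group} give (ii).

It remains to prove the last estimate. By \eqref{TV} we may replace $P_t$ with $P^0_t$. By \eqref{gauss}, the quantity to be estimated is then
\[
\int g_t(W)\int_{\mathcal C}\big|\one_{\tilde E}\big((X,0)\cdot(W,t)\big)-\one_{\tilde E}(X,0)\big|\,dX\,dW .
\]
When $r=|(W,t)|$ is small, the inner integrand vanishes unless $X\in(\p E\cap\mathcal C')_{Cr}$, where $\mathcal C'\subset\Omega$ is a compact neighbourhood of $\mathcal C$. By (ii), the inner integral is at most $C|(W,t)|$ for all $W$. By scaling, $\int g_t(W)|(W,t)|\,dW=C\sqrt t$, and the proof is complete.
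\end{proof}

The following example shows that the bound on $S$ is optimal.

\begin{proposition}\label{P:example}
Let $\sA=\Delta_v+\langle v,\nabla_x\rangle$ in $\R^{2n}$, and let $E=\{x_1>0\}$. Then $E$ is a $0$-minimiser in $\R^{2n}$, and $S=\p E$. If $\mathcal C$ is a large closed ball centred at the origin, then $|(S\cap\mathcal C)_r|\ge cr^2$ for $0<r\le1$.
\end{proposition}

\begin{proof}
Let $X=(v,x)$ and $Y=(w,y)$. Under the probability measures $p(X,Y,t)\,dY$ and $p(Y,X,t)\,dY$, the variable $y_1-x_1$ is Gaussian with the same variance $2t^3/3$, and with the opposite means $tv_1$ and $-tv_1$. Let $J_\tau$ be defined like $J$, integrating only over $t>\tau$, and let $I_\tau$ be its interaction. It follows that $\int J_\tau(X,Y)\sgn(x_1-y_1)\,dY=0$. For bounded $A\subset E$ we deduce, by antisymmetry on $A\times A$,
\[
I_\tau(A,E^c)-I_\tau(A,E\setminus A)\le\int_A\int_{A^c}J_\tau(X,Y)\sgn(x_1-y_1)\,dY\,dX=0 .
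\]
Letting $\tau\to0$ gives \eqref{min} with $\Lambda=0$. The same argument applies to $E^c$.

The hyperplane $\p E$ is nowhere a graph in a velocity direction, so $S=\p E$ by part (i) of Theorem \ref{T:main}. If $v_1\ge1$ and $|x_1|<r^2$, then $e^{tB}X\in\p E$ for some $|t|<r^2$. This gives the lower bound.
\end{proof}

We conclude with the

\begin{proof}[Proof of Theorem \ref{T:iso}]
Here $B=B_0$. Put $\kappa=1-2s/D_0\in(0,1)$, and let $\mathcal I$ be the infimum. It is finite, since Euclidean balls have finite $s$-perimeter. The quotient is invariant under the dilations $\delta_r$, and under translations by vectors of $\operatorname{Ker}B$.

The function $\omega(t)=\|P_t\one_E-\one_E\|_1$ is subadditive, and $\int_0^\infty t^{-1-s}\omega(t)\,dt\le\Per(E)$. Hence
\begin{equation}\label{omega}
\omega(t)\le\frac2t\int_0^t\omega(\tau)\,d\tau\le2t^s\,\Per(E).
\end{equation}
If $|E|=1$, then $\omega(t)\ge1-Ct^{-D_0/2}$ by \eqref{gauss}. Thus $\mathcal I>0$, as was shown in \cite{GTiso}.

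Let $E_i$ be a minimising sequence with $|E_i|=1$. By \eqref{omega} there is $t_0>0$ such that $f_i=P_{t_0}\one_{E_i}$ satisfies $\int_{E_i}f_i>\frac34$ for all $i$. Choose $X_i$ with $f_i(X_i)\ge\frac34$. The functions $f_i$ are uniformly Lipschitz, and $\int f_i=1$. For $\tau\le1$, using \eqref{gauss} and \eqref{omega}, we have
\[
|f_i(e^{\tau B}X)-f_i(X)|\le|f_i(e^{\tau B}X)-P_\tau f_i(X)|+\|P_{t_0}(P_\tau\one_{E_i}-\one_{E_i})\|_\infty\le C\tau^s .
\]
Hence $f_i\ge\frac14$ on a Euclidean neighbourhood of fixed width of the curve $\{e^{\tau B}X_i\mid0\le\tau\le\tau_0\}$, for a fixed $\tau_0>0$. Since $\int f_i=1$, these curves have bounded diameter. They are polynomial of degree at most $q$, and so their initial velocities $BX_i$ are bounded. After translations in $\operatorname{Ker}B$, we may assume that $X_i$ is bounded.

For each $t>0$ the functions $P_t\one_{E_i}$ are equicontinuous. By \eqref{omega}, a subsequence of $E_i$ therefore converges in $L^1_{loc}$ and a.e. to a set $E$. Since $f_i(X_i)\ge\frac34$, we have $0<|E|\le1$.

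We now apply the Brezis-Lieb lemma \cite{BL} to the functions $\one_{E_i}(X)-\one_{E_i}(Y)$ in $L^1(J\,dX\,dY)$. Since $\one_{E_i\setminus E}=(\one_{E_i}-\one_E)_+$, it gives
\[
\Per(E_i)\ge\Per(E)+\Per(E_i\setminus E)+o(1).
\]
In the limit, $\mathcal I\ge\mathcal I\big(|E|^\kappa+(1-|E|)^\kappa\big)$. This forces $|E|=1$, and $E$ is optimal.

Finally, let $E$ be any optimal set. After a dilation we may assume $|E|=1$. For every set $F$ of finite measure,
\[
\Per(F)\ge\mathcal I|F|^\kappa\ge\mathcal I\min\{|F|,1\}\ge\Per(E)-\mathcal I\,|E\triangle F| .
\]
Thus $E$ is an $\mathcal I$-minimiser in $\RN$, and Theorem \ref{T:main} applies. If $S$ were all of $\p E$, then by (iii) the function $\one_E$ would not depend on $X^{(0)}$. This is impossible, since $0<|E|<\infty$.
\end{proof}

\end{document}
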